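\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\U}{{\mathcal{U}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{From matchings to spanning spheres in uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimum codegree $n/k$ forces a near perfect matching in a large $n$-vertex $k$-uniform hypergraph. Georgakopoulos, Haslegrave, Montgomery, and Narayanan conjectured that it also forces a spanning triangulation of the $(k-1)$-sphere, and proved this asymptotically for $k=3$. We determine the threshold for every $k\ge 4$. It is $(1/3+o(1))n$ regardless of $k$, and it is the same for every closed connected triangulable $(k-1)$-manifold. Thus the conjecture fails for all $k\ge 4$. We also disprove the weaker conjecture of Illingworth, Lang, M\"uyesser, Parczyk, and Sgueglia that codegree $n/k$ forces a spanning tight component: codegree $n/(\log k)^{O(1)}$ does not suffice.
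\end{abstract}

\section{Introduction}

A {\it $k$-graph} $H$ has a vertex set $V(H)$ and a set of edges, each of which is a $k$-subset of $V(H)$. We identify $H$ with its edge set. For a $(k-1)$-set $S$, let $N_H(S):=\{v: S\cup\{v\}\in H\}$. The minimum of $|N_H(S)|$ is the {\it minimum codegree} $\delta_{k-1}(H)$. The {\it link} $L_H(B)$ of a set $B$ has vertex set $V(H)\setminus B$ and edges $e\setminus B$, where $B\subseteq e\in H$. We write $S+v$ and $S-v$ for $S\cup\{v\}$ and $S\setminus\{v\}$.

Dirac's theorem gives a single degree condition for a graph to have a perfect matching and a Hamilton cycle. Its extension to matchings in hypergraphs has been studied for two decades. R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS} found the codegree threshold for perfect matchings. Han \cite{Han} showed that $\delta_{k-1}(H)\ge n/k$ forces a matching covering all but at most $k$ of the $n$ vertices when $n$ is large. The vertex degree threshold for perfect matchings in $3$-graphs is due to K\"uhn, Osthus, and Treglown \cite{KOT} and to Khan \cite{Kh}, and Lu, Yu, and Yuan \cite{LYY} proved its rainbow version. After the recent proof of Feige's conjecture (see \cite{MS}), the degree thresholds for perfect matchings were determined in all uniformities \cite{HLWY}, and the Erd\H{o}s matching conjecture was proved for large matchings \cite{CSW}.

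It is natural to ask next which {\it connected} spanning structures are forced by such conditions. Call two edges of a $k$-graph {\it adjacent} if they share $k-1$ vertices. The connected classes of edges under adjacency are the {\it tight components}. Throughout, $\M$ denotes a closed connected triangulable $(k-1)$-manifold. A {\it copy of $\M$} is a $k$-graph whose edges generate a simplicial complex homeomorphic to $\M$. A subgraph of $H$ is {\it spanning} if its edges cover $V(H)$. Thus a Hamilton cycle in a graph is a spanning copy of the $1$-sphere.

Answering a question of Conlon and of Gowers, Georgakopoulos, Haslegrave, Montgomery, and Narayanan \cite{GHMN} proved that, for $k=3$, the codegree threshold for a spanning copy of any fixed surface is $(1/3+o(1))n$. They conjectured that, for every $k$, the condition $\delta_{k-1}(H)\ge n/k$ forces a spanning copy of the $(k-1)$-sphere. Illingworth, Lang, M\"uyesser, Parczyk, and Sgueglia \cite{ILMPS} showed that $(1/2+o(1))n$ suffices, even under a weaker notion of codegree. They also stated the weaker conjecture that $\delta_{k-1}(H)\ge n/k$ forces a spanning tight component. This holds for $k=3$ \cite{GHM}, and Di Braccio, Hearn, Lada, Neve, and Zhang \cite{DHLNZ} recently proved it for $k=4$.

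In this paper, we determine the threshold for spanning spheres asymptotically in all remaining dimensions.

\begin{theorem}\label{upper}
Let $k\ge 4$ and $\varepsilon>0$, let $\M$ be a closed connected triangulable $(k-1)$-manifold, and let $n$ be sufficiently large. Then every $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge (1/3+\varepsilon)n$ contains a spanning copy of $\M$.
\end{theorem}

The constant $1/3$ is sharp, so the conjecture of \cite{GHMN} is false for every $k\ge 4$.

\begin{theorem}\label{lower}
For $k\ge 4$ and $n\ge 3k$, there is an $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge \lfloor n/3\rfloor-k$ which contains no spanning copy of any closed connected $(k-1)$-manifold.
\end{theorem}

The conjecture on tight components fails as well, once $k$ is large.

\begin{theorem}\label{comp}
There is an absolute constant $c_0>0$ such that, for every $k\ge 3$ and all sufficiently large $n$, some $n$-vertex $k$-graph $H$ satisfies
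\[
\delta_{k-1}(H)\ge \frac{c_0\,n}{(\log k)^{24}},
\]
while each tight component of $H$ misses at least $n/(7k^3)$ vertices.
\end{theorem}

From now on, a {\it sphere} is a $k$-graph generating a piecewise linear (PL) triangulation of the $(k-1)$-sphere. We use the following standard facts (see, for example, \cite{Mu,RS}).
\begin{itemize}
\item[$(T1)$] A copy $\Sigma$ of $\M$ has only one tight component. For any $(k-2)$-set $B$ contained in an edge of $\Sigma$, the edges of $L_\Sigma(B)$ form a single cycle.
\item[$(T2)$] Joins, suspensions, and stellar subdivisions of PL spheres are PL spheres.
\item[$(T3)$] Suppose $\Sigma$ is a copy of $\M$, $\Gamma$ is a sphere, and $V(\Sigma)\cap V(\Gamma)$ is an edge $e$ of both. Then $(\Sigma\cup\Gamma)\setminus\{e\}$ is a copy of $\M$ covering $V(\Sigma)\cup V(\Gamma)$, and it is a sphere if $\Sigma$ is. We call this operation {\it gluing} along $e$.
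\end{itemize}

We prove Theorem~\ref{lower} in Section 2 and Theorem~\ref{comp} in Section 3. The rest of the paper is independent of these two sections. In Section 4, we show that codegree $n/3$ forces some $(k-2)$-set to have a connected link. From this we obtain a well connected subgraph whose shadow meets the link of every vertex in many edges. In Section 5, we build the spheres used for connecting, absorbing, and covering. In Section 6, we prove the absorbing and covering lemmas, and in Section 7 we complete the proof of Theorem~\ref{upper}.

The absorbing method is due to R\"odl, Ruci\'nski, and Szemer\'edi (see \cite{RRS}). The idea of gluing spheres inside blow-ups of small sampled subgraphs comes from \cite{ILMPS}; see also \cite{LS}.

\section{The extremal construction}

In this section, we prove Theorem~\ref{lower}. The obstruction comes from the second part of $(T1)$: the link of a $(k-2)$-set in a manifold cannot cross a cut vertex or a bridge of its link in $H$.

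Let $Z=\{z_c: c\in\Z_3\}$ consist of three {\it special} vertices. Give each of the other $n-3$ vertices, called {\it ordinary}, a type $t(v)\in\Z_3$, using the three types as equally as possible. For a set $S$ of ordinary vertices, define the following elements of $\Z_3$:
\[
\sigma(S)=\sum_{v\in S}t(v),\qquad \tau(S)=\sum_{v\in S}t(v)^2,
\]
\[
\varphi(S)=\tau(S)+\sigma(S)^2,\qquad \gamma(S)=\tau(S)-\sigma(S)^2 .
\]
Expanding modulo $3$, we have, for every ordinary $u\notin S$,
\begin{equation}\label{id}
\varphi(S+u)=\gamma(S)-\bigl(t(u)-\sigma(S)\bigr)^2 .
\end{equation}

Let $e$ be a $k$-set and let $S=e\setminus Z$. We decide whether $e\in H$, and assign colors to edges, as follows.
\begin{itemize}
\item[$(E0)$] If $e\cap Z=\emptyset$, then $e\in H$ if and only if $\sigma(S)=0$. Its color is $\tau(S)$.
\item[$(E1)$] If $e\cap Z=\{z_c\}$, then $e\in H$ if and only if $\varphi(S)\ne c$ and $\tau(S)\ne c-1$. Its color is $\varphi(S)$.
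\item[$(E2)$] If $e\cap Z=Z-z_c$, then $e\in H$ if and only if $\tau(S)\ne c$. Its color is $c$.
\item[$(E3)$] If $Z\subseteq e$, then $e\in H$. It has no color.
\end{itemize}
Note that no edge of color $c$ contains $z_c$. Note also that all edges containing a given ordinary $(k-1)$-set $S$ have color $\varphi(S)$, since an ordinary vertex completing $S$ to an edge has type $-\sigma(S)$.

\begin{lemma}\label{codeg}
$\delta_{k-1}(H)\ge\lfloor n/3\rfloor-k$.
\end{lemma}

\begin{proof}
Let $T$ be a $(k-1)$-set and $S=T\setminus Z$. Each type has at least $\lfloor n/3\rfloor-1$ vertices. So it suffices to find a type $t$ such that $T+u\in H$ for all $u\notin T$ of type $t$.

If $T\cap Z=\emptyset$, take $t=-\sigma(S)$. If $T\cap Z=Z-z_c$, take $t$ with $\tau(S)+t^2\ne c$. If $Z\subseteq T$, take any $t$.

Now suppose $T\cap Z=\{z_c\}$. By $(E1)$, $T+u$ is an edge if $\varphi(S+u)=c+1$. It is also an edge if $\varphi(S+u)=c-1$ and $\sigma(S+u)\ne0$. Hence, by \eqref{id}, we may take $t=\sigma(S)$ when $\gamma(S)=c+1$, any $t\ne\sigma(S)$ when $\gamma(S)=c-1$, and any $t\notin\{\sigma(S),-\sigma(S)\}$ when $\gamma(S)=c$.
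\end{proof}

\begin{lemma}\label{mono}
Let $B$ be a set of $k-2$ ordinary vertices, and give each edge $xy$ of $L_H(B)$ the color of $B+x+y$. Then every cycle of $L_H(B)$ is monochromatic.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(B)$. Let $X$ be the set of ordinary vertices of type $\sigma(B)$, and let $Y$ be the set of all other ordinary vertices. By \eqref{id}, edges of $L_H(B)$ meeting $X$ have color $\gamma$, and edges meeting $Y$ have color $\gamma-1$. Therefore,
\begin{itemize}
\item the edges of color $\gamma$ lie in $X\cup\{z_{\gamma-1},z_{\gamma+1}\}$,
\item the edges of color $\gamma-1$ lie in $Y\cup\{z_{\gamma},z_{\gamma+1}\}$, and
\item the only possible edge of color $\gamma+1$ is $z_{\gamma-1}z_\gamma$.
\end{itemize}

Suppose $\sigma(B)\ne0$. Then $\tau(B)=\gamma+1$, so by $(E2)$ there is no edge of color $\gamma+1$. The other two color classes share at most the vertex $z_{\gamma+1}$. Hence no cycle uses both.

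Suppose $\sigma(B)=0$. Then $\tau(B)=\gamma$, and $\tau(B+u)=\gamma$ for $u\in X\setminus B$. By $(E1)$ and $(E2)$, no edge of color $\gamma$ contains $z_{\gamma+1}$. So the classes of colors $\gamma$ and $\gamma-1$ are vertex disjoint, and $z_{\gamma-1}z_\gamma$ is a bridge. Again every cycle is monochromatic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
The codegree bound is Lemma~\ref{codeg}. Let $\Sigma\subseteq H$ be a copy of a closed connected $(k-1)$-manifold.

We first show that any two adjacent colored edges $e,f\in\Sigma$ have the same color. If $e\cap f$ contains two special vertices, this follows from $(E2)$. Otherwise $e\cap f$ contains an ordinary $(k-2)$-set $B$. By $(T1)$, the pairs $e\setminus B$ and $f\setminus B$ lie on a common cycle of $L_H(B)$, and Lemma~\ref{mono} applies.

Next, suppose some $e\in\Sigma$ contains $Z$. The link of $e-z_1-z_2$ in $\Sigma$ is a cycle through the edge $z_1z_2$. The rest of this cycle is a path from $z_1$ to $z_2$, of length at least two, whose inner vertices are ordinary. This path gives a sequence of colored edges of $\Sigma$ in which consecutive edges are adjacent. The first has color $2$ and the last has color $1$, a contradiction.

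Hence all edges of $\Sigma$ are colored. By $(T1)$, they have a common color $c$. Then $\Sigma$ does not cover $z_c$.
\end{proof}

\section{Tight components}

In this section, we prove Theorem~\ref{comp}. Let $D=\lceil\log_{3/2}k\rceil$ and $\Omega=\{0,1,2\}^D$. Let $P$ be a finite set of vertices, each having an {\it address} in $\Omega$. Let $\A$ be the family of subsets of $P$ of size at most $k-1$.

We will color each $(k-1)$-set by an address that it does not use. The first step is a rule under which nearby sets receive few different colors. It was suggested by the Sperner labelings with few colors per cell of Mirzakhani and Vondr\'ak \cite{MV}.

\begin{lemma}\label{select}
There is a map $f:\A\to\Omega$ such that, for every $A\in\A$,
\begin{itemize}
\item[$(i)$] no vertex of $A$ has address $f(A)$, and
\item[$(ii)$] for $r\ge1$, the set $\Lambda_r(A):=\{f(A'): A'\in\A,\ |A'|=|A|,\ |A'\setminus A|\le r\}$ has size at most $(3D+2)^{2r}$.
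\end{itemize}
\end{lemma}

\begin{proof}
For $y=(y_0,y_1,y_2)\in\Z^3$ and $i\in\{0,1,2\}$, let $\Phi_i(y)=y_{i+1}-y_{i-1}+i/3$, with subscripts taken modulo $3$. Let $s(y)$ be the unique $i$ maximizing $\Phi_i(y)$. We need two properties of this rule.

\begin{itemize}
\item[(a)] If $y\ge0$, then $y_{s(y)}\le\frac23(y_0+y_1+y_2)$.
\end{itemize}
Indeed, let $i=s(y)$. From $\Phi_i>\Phi_{i-1}$ and integrality we get $y_{i+1}-y_{i-1}\ge y_i-y_{i+1}$. So $y_i\le2y_{i+1}$.

\begin{itemize}
\item[(b)] For $y\in\Z^3$ and $\lambda\in\Z$, at most one $i$ satisfies $s(y+\lambda{\bf e}_i)=i$, where ${\bf e}_i$ is the $i$th unit vector.
\end{itemize}
Otherwise this holds for some $i$ and for $j\equiv i+1$. Then $\Phi_i(y)>\Phi_j(y)-\lambda$ and $\Phi_j(y)>\Phi_i(y)+\lambda$, which is impossible.

We define $f(A)=(c_1,\ldots,c_D)$ digit by digit. Given $c_1,\ldots,c_{\ell-1}$, let $y_i$ count the vertices of $A$ whose addresses begin with $(c_1,\ldots,c_{\ell-1},i)$, and put $c_\ell=s(y)$. By (a), at most $(2/3)^D(k-1)<1$ vertices of $A$ have address $f(A)$. This proves $(i)$.

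For $(ii)$, fix $A$ and let $c=f(A')$. Give each $z\in A\triangle A'$ the record $(\ell,c_\ell)$, where $\ell$ is the first position in which the address of $z$ differs from $c$. If there is no such position, the record is $\infty$. List the records for $A'\setminus A$ and for $A\setminus A'$, padding each list with blanks to length $r$. There are at most $(3D+2)^{2r}$ pairs of lists, so it suffices to show that the lists determine $c$.

Suppose $c_1,\ldots,c_{\ell-1}$ are known. If some record has position $\ell$, then it reveals $c_\ell$. Otherwise, every vertex of $A\triangle A'$ with the known prefix has $\ell$th digit $c_\ell$, and these are exactly the vertices whose records have position greater than $\ell$ (including $\infty$). Let $\lambda$ be the number of them in $A'$ minus the number in $A$; this is determined by the lists. If $y$ is the count vector of $A$ at the known prefix, then that of $A'$ is $y+\lambda{\bf e}_{c_\ell}$. Hence (b) determines $c_\ell$.
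\end{proof}

Next, we add a memory that preserves the color while vertices of $A$ are deleted one at a time. Each update of the memory is taken from a small set.

\begin{lemma}\label{memory}
There are an abelian group $G$, a set $Y\subseteq G$ with $|Y|=O(D^8)$, and a map $\chi:\A\times G\to\Omega$ such that, for all $A\in\A$ and $x\in G$,
\begin{itemize}
\item[$(i)$] no vertex of $A$ has address $\chi(A,x)$, and
\item[$(ii)$] some $g\in Y$ satisfies $\chi(A-z,x+g)=\chi(A,x)$ for all $z\in A$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b=(3D+2)^2$ and choose a prime $p$ with $3Db\le p\le6Db$. Regard each $c\in\Omega$ as the coefficient vector of a polynomial $h_c$ over $\F_p$ of degree less than $D$. Take $f$ and $\Lambda_r$ from Lemma~\ref{select}, but enlarge $\Lambda_D(A)$ to all of $\Omega$. Then $|\Lambda_r(A)|\le b^r$ for $1\le r\le D$.

Fix $A\in\A$, and choose $\alpha_1,\ldots,\alpha_D\in\F_p$ independently and uniformly. Consider the pairs $(r,c)$ such that $1\le r\le D$, $c\in\Lambda_r(A)\setminus\{f(A)\}$, and $h_c(\alpha_i)=h_{f(A)}(\alpha_i)$ for all $i\le r$. Their expected number is at most $\sum_{r\ge1}(bD/p)^r<1$. Fix a choice with no such pair, and put $\nu_i(A)=(\alpha_i,h_{f(A)}(\alpha_i))\in\F_p^2$. Having done this for every $A$, we obtain:
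\begin{equation}\label{name}
\text{if $f(A')\in\Lambda_r(A)$ and $\nu_i(A')=\nu_i(A)$ for all $i\le r$, then $f(A')=f(A)$.}
\end{equation}

Let $G=\Z_{D+1}\times(\F_p^2)^D$, and write its elements as $x=(r;x_1,\ldots,x_D)$ with $0\le r\le D$. Let $Y$ consist of the elements in which at most one $x_i$ is nonzero. Then $|Y|\le(D+1)Dp^2=O(D^8)$.

Call $A_0\in\A$ an {\it origin} of $(A,x)$ if
\[
A\subseteq A_0,\qquad \min\{|A_0\setminus A|,D\}=r\ge1,\qquad x_i=\nu_i(A_0)\ \text{ for all } i\le r.
\]
Any two origins $A_0,A_0'$ satisfy $f(A_0')\in\Lambda_r(A_0)$, so $f(A_0')=f(A_0)$ by \eqref{name}. Let $\chi(A,x)$ be this common value, and put $\chi(A,x)=f(A)$ if there is no origin. Then $(i)$ follows from Lemma~\ref{select}$(i)$.

For $(ii)$, let $A_0$ be an origin of $(A,x)$, or let $A_0=A$ if there is none. Put $r'=\min\{|A_0\setminus A|+1,D\}$. Obtain $x'$ from $x$ by replacing $r$ with $r'$ and $x_{r'}$ with $\nu_{r'}(A_0)$. Then $x'-x\in Y$, and $A_0$ is an origin of $(A-z,x')$ for every $z\in A$.
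\end{proof}

We now show that an unordered set of vertices can store such a memory.

\begin{lemma}\label{store}
Let $Y$ be a nonempty finite subset of an abelian group $G$, and let $q\ge|Y|$ be odd. There is a set of $9q^3$ types with the following property. For any finite set $Q$ of vertices with these types, there is a map $X:2^Q\to G$ such that, for all $B\subseteq Q$ and $g\in Y$, there is a type for which every $u\in Q\setminus B$ of that type satisfies
\[
X(B+u)=X(B)+g\qquad\text{and}\qquad X(B+u-y)=X(B)\ \text{ for all } y\in B.
\]
\end{lemma}

\begin{proof}
Let $J=\Z_q\times\Z_3$. Define $\psi:J\to\Z_q$ by $\psi(h,i)=ih$, where $i$ is read as an integer in $\{0,1,2\}$. For a multiset $M$ of elements of $J$ with sum $\sum M$, put
\[
\Psi(M)=\sum_{a\in M}\psi(a)+\psi\Bigl(-\sum M\Bigr).
\]

\begin{itemize}
\item[(a)] If $a=-\sum M$, then $\Psi(M+a-a')=\Psi(M)$ for all $a'\in M$.
\end{itemize}
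Indeed, both sides equal the sum of $\psi$ over the multiset $M+a$.

\begin{itemize}
\item[(b)] As $a$ ranges over $J$, the value $\Psi(M+a)$ ranges over all of $\Z_q$.
\end{itemize}
To see this, write $-\sum M=(h_0,i_0)$ and choose distinct $i,i'\in\{0,1,2\}$ with $i+i'\equiv i_0\pmod 3$. For $a=(h,i)$, the value $\Psi(M+a)$ is a constant plus $(i-i')h$, and $i-i'$ is invertible modulo $q$.

The type of a vertex $y$ is a triple $(t(y),a_0(y),a_1(y))\in\Z_q\times J\times J$. Fix a surjection $\pi:\Z_q\to Y$. For $B\subseteq Q$, let $j\in\{0,1\}$ be the parity of $|B|$, and put
\[
\mu(B)=\Psi\bigl((a_j(y))_{y\in B}\bigr)-\sum_{y\in B}t(y),\qquad
X(B)=\sum_{y\in B}\pi(t(y))+\pi(\mu(B)).
\]

Given $B$ and $g$, we choose the type of $u$ as follows. Put $t(u)=\mu(B)$ and $a_j(u)=-\sum_{y\in B}a_j(y)$. By (b), we can then choose $a_{1-j}(u)$ so that $\pi(\mu(B+u))=g$. This gives $X(B+u)=X(B)+g$. For $y\in B$, property (a) gives $\mu(B+u-y)=t(y)$, and hence $X(B+u-y)=X(B)$.
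\end{proof}

\begin{proof}[Proof of Theorem~\ref{comp}]
Split the $n$ vertices into sets $P,Q$ with $|P|=\lfloor n/2\rfloor$, and distribute the addresses as equally as possible over $P$. Take $G,Y,\chi$ from Lemma~\ref{memory}. Apply Lemma~\ref{store} with $q\le|Y|+1$, distributing the types as equally as possible over $Q$. Give each $(k-1)$-set $S$ the color $\chi(S\cap P,X(S\cap Q))$. Let $H$ consist of the $k$-sets all of whose $(k-1)$-subsets have the same color.

All $(k-1)$-subsets of the edges in one tight component have a common color $c$. By Lemma~\ref{memory}$(i)$, the component misses every vertex with address $c$. As $3^D\le3k^3$, there are at least $n/(7k^3)$ such vertices when $n$ is large.

Let $S$ be a $(k-1)$-set, $A=S\cap P$, and $B=S\cap Q$. Take $g$ from Lemma~\ref{memory}$(ii)$ for $(A,X(B))$, and let $u\in Q\setminus B$ have the type given by Lemma~\ref{store} for $B$ and $g$. For $y\in B$, the set $S+u-y$ has color $\chi(A,X(B))$. For $z\in A$, the set $S+u-z$ has color $\chi(A-z,X(B)+g)=\chi(A,X(B))$. Thus $S+u\in H$. Hence $\delta_{k-1}(H)\ge n/(18q^3)-k$, where $q^3=O((\log k)^{24})$.
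\end{proof}

\section{Connected links}

We turn to Theorem~\ref{upper}. The first part of the next lemma is the source of the constant $1/3$.

\begin{lemma}\label{link}
Let $G$ be a $k$-graph on $s\ge k\ge3$ vertices with $\delta_{k-1}(G)\ge s/3$. Then
\begin{itemize}
\item[$(i)$] $L_G(B)$ is connected for some $(k-2)$-set $B$, and
\item[$(ii)$] $G$ has at most $3^k$ tight components.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$, we may assume $k=3$, by passing to the link of a $(k-3)$-set. Suppose that every vertex has a disconnected link. For each vertex $x$, divide $V(G)-x$ into two nonempty sides with no edge of $L_G(x)$ between them. Each side has more than $(s-1)/3$ vertices. Say that $x$ {\it splits} the triple $xyz$ if $y$ and $z$ lie on different sides. The number of pairs consisting of a triple and a vertex splitting it is at least
\[
\frac29\,s(s-1)^2>\frac43\binom s3 .
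\]

At least a third of all triples are edges, and no vertex splits an edge. If $xyz$ is not an edge, then $N_G(xy)$, $N_G(xz)$, and $N_G(yz)$ lie in a set of $s-3$ vertices, so two of them meet. Say $w\in N_G(xy)\cap N_G(xz)$. Then $ywz$ is a path in $L_G(x)$, so $x$ does not split $xyz$. Hence the number of pairs is at most $2\cdot\frac23\binom s3$, a contradiction.

For $(ii)$, start with an ordered edge and replace its $k$ entries in turn, keeping an edge at each step. There are at least $s/3$ choices each time. So each tight component contains at least $(s/3)^k$ of the $s^k$ ordered $k$-tuples.
\end{proof}

We need a robust form of Lemma~\ref{link}. For this we use the following standard lemma, which goes back to Gowers \cite{Go}. Loops are allowed.

\begin{lemma}\label{walks}
For every $c>0$ there is $c'>0$ such that the following holds. Every graph with $N$ vertices and at least $cN^2$ ordered adjacent pairs has a set of at least $c'N$ vertices, any two of which (possibly equal) are joined by at least $c'N^3$ walks of length four.
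\end{lemma}

\begin{proof}
Call an ordered pair {\it poor} if it has fewer than $\beta N$ common neighbors, where $\beta=c^2/32$. Let $Y$ be the neighborhood of a random vertex, and let $b$ be the number of poor pairs in $Y^2$. The expectation of $|Y|^2-16b$ is at least $c^2N^2-16\beta N^2=c^2N^2/2$. So some $Y$ satisfies $|Y|\ge cN/2$ and $b\le|Y|^2/16$.

At least $3|Y|/4$ vertices of $Y$ form a poor pair with at most $|Y|/4$ vertices of $Y$. Any two of these are joined by at least $(|Y|/2)(\beta N)^2$ walks of length four.
\end{proof}

Let $H$ be a $k$-graph, let $C\subseteq H$, and let $r\ge k$. When taking unions, we identify a tuple with its set of entries. A nonempty set $R\subseteq V(H)$ is {\it $\eta$-rich} (for $C$ and $r$) if the following hold.
\begin{itemize}
\item[$(R1)$] For all $e,f\in C$, there are at least $\eta|R|^r$ tuples $X\in R^r$ such that $e$ and $f$ lie in one tight component of $H[e\cup f\cup X]$.
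\item[$(R2)$] For every $z\in V(H)$, there are at least $\eta|R|^k$ tuples $(u_1,\ldots,u_k)\in R^k$ such that $\{u_1,\ldots,u_k\}\in C$ and $\{u_1,\ldots,u_{k-1},z\}\in H$.
\end{itemize}
Note that deleting at most $\eta|R|/(2r)$ vertices from an $\eta$-rich set $R$ leaves an $(\eta/2)$-rich set.

\begin{lemma}\label{core}
For $k\ge3$ and $\varepsilon>0$, there are $r\ge k$ and $\eta>0$ such that the following holds for large $n$. If $H$ is an $n$-vertex $k$-graph with $\delta_{k-1}(H)\ge(1/3+\varepsilon)n$, then $V(H)$ is $\eta$-rich for some $C\subseteq H$.
\end{lemma}

\begin{proof}
Let $V=V(H)$, $K=3^k$, and $c=1/(2(K+1)^2)$. Take $c'$ from Lemma~\ref{walks}. Then choose $s$ large in terms of $k,\varepsilon,c'$.

Call a tuple $U$ of vertices {\it typical} if its entries are distinct and $\delta_{k-1}(H[U])\ge|U|/3$. By Chernoff's bound and a union bound, a uniformly random tuple of length $s$ or $(K+1)s$ is typical with probability at least $1-1/(2K+4)$. For each typical $U\in V^s$, use Lemma~\ref{link}$(i)$ to fix a $(k-2)$-set $B(U)$ with connected link in $H[U]$. All edges of $H[U]$ containing $B(U)$ lie in one tight component of $H[U]$, which we denote by $C(U)$.

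Call $X\in V^{(K-1)s}$ a {\it witness} for two typical tuples $U,U'\in V^s$ if $C(U)$ and $C(U')$ lie in one tight component of $H[U\cup U'\cup X]$. Define a graph on $V^s$ by joining two typical tuples if they have at least $cn^{(K-1)s}$ witnesses.

We claim that this graph has at least $cn^{2s}$ ordered adjacent pairs. Choose $U_0,\ldots,U_K\in V^s$ independently and uniformly. With probability at least $1/2$, all of them and their concatenation are typical. In that case, by Lemma~\ref{link}$(ii)$, two of the $C(U_i)$ lie in one tight component of $H[U_0\cup\cdots\cup U_K]$. So, by symmetry, with probability at least $1/(K+1)^2=2c$, the tuples $U_0,U_1$ are typical and $(U_2,\ldots,U_K)$ is a witness for them. The claim follows.

Let $\U\subseteq V^s$ be the set given by Lemma~\ref{walks}. Then $|\U|\ge c'n^s$, and all members of $\U$ are typical. Define
\[
C=\{e\in H:\ e\in C(U)\text{ for at least }c'n^{s-k}/4\text{ tuples }U\in\U\}.
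\]

To prove $(R1)$, let $e,f\in C$. Choose $U,U'\in\U$ with $e\in C(U)$ and $f\in C(U')$, a walk of length four from $U$ to $U'$, and a witness for each step of the walk. Form $X$ by concatenating $U\setminus e$, $U'\setminus f$, the three inner tuples of the walk, and the four witnesses. Its length is $r:=2(s-k)+3s+4(K-1)s$, and $e,f$ lie in one tight component of $H[e\cup f\cup X]$. There are at least $(c'/4)^2c'c^4n^r$ choices, and each $X$ arises from at most $s^{2k}$ of them.

To prove $(R2)$, let $z\in V$. By the definition of $C$, at most $c'n^s/4$ tuples $U\in\U$ have $C(U)\not\subseteq C$. Call a tuple $U\in V^s$ with distinct entries {\it bad} if $z\in U$, or if $N_H(B+z)\cap U=\emptyset$ for some $(k-2)$-set $B\subseteq U$. The number of bad tuples is at most
\[
\bigl(s/n+s^k(2/3)^{s-k}\bigr)n^s\le c'n^s/4 .
\]
So at least $c'n^s/2$ tuples $U\in\U$ are not bad and satisfy $C(U)\subseteq C$. Each of them contains a vertex $u$ with $B(U)+u+z\in H$. Being typical, it also contains a vertex $v$ with $B(U)+u+v\in C(U)$. Thus $(B(U),u,v)$, with $B(U)$ in any order, is a $k$-tuple as in $(R2)$. Each $k$-tuple arises from at most $s^kn^{s-k}$ tuples $U$, so we obtain at least $c'n^k/(2s^k)$ different ones.

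Hence $(R1)$ and $(R2)$ hold with some $\eta=\eta(k,\varepsilon)>0$.
\end{proof}

\section{Partite spheres and connections}

A $k$-graph is {\it $k$-partite} if its vertices are divided into $k$ classes so that every edge is a transversal of the classes. The {\it octahedron} is the complete $k$-partite $k$-graph with all classes of size two; it is a sphere.

The first two spheres in the next lemma, variants of which appear in \cite{ILMPS}, differ by one vertex and will serve as absorbers. In the third, almost all vertices lie in one class. This is the only place where the proof of Theorem~\ref{upper} needs $k\ge4$. Joins were used in a similar way by Nevo, Santos, and Wilson \cite{NSW} to obtain $3$-spheres with quadratically many cells.

\begin{lemma}\label{spheres}
For $k\ge4$ and $m\ge2$, there are $k$-partite spheres, each with two disjoint edges, whose class sizes are
\[
(i)\ (2,\ldots,2,3,3,2),\qquad (ii)\ (2,\ldots,2,3,3,3),\qquad (iii)\ (2,\ldots,2,m,m,2m,m^2).
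\]
Moreover, every $\M$ has a $k$-partite copy with two disjoint edges.
\end{lemma}

\begin{proof}
Suspension adds a class of size two and preserves the existence of two disjoint edges. So it suffices to treat $(i)$ and $(ii)$ for $k=3$, and $(iii)$ for $k=4$. For $(i)$, take the suspension of a $6$-cycle. For $(ii)$, glue two octahedra.

For $(iii)$, take the join of the cycles $a_1x_1\cdots a_mx_m$ and $b_1y_1\cdots b_my_m$. This is a $3$-sphere in which every facet contains exactly one pair $x_iy_j$. For all $i,j$, perform a stellar subdivision of the face $x_iy_j$ with a new vertex $w_{ij}$. The resulting sphere is $4$-partite with classes $\{a_i\}$, $\{b_j\}$, $\{x_i\}\cup\{y_j\}$, and $\{w_{ij}\}$. It contains the disjoint edges $a_1b_1x_1w_{11}$ and $a_2b_2x_2w_{22}$.

Finally, the barycentric subdivision of a triangulation of $\M$ is $k$-partite. Gluing an octahedron to it creates two disjoint edges and keeps it $k$-partite.
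\end{proof}

We use the following form of a theorem of Erd\H{o}s \cite{Er}, with supersaturation \cite{ES}.

\begin{lemma}[Erd\H{o}s; Erd\H{o}s and Simonovits]\label{box}
For positive integers $h,\ell$ and $\beta>0$, there are $\zeta>0$ and $m_0$ such that the following holds. Let $X_1,\ldots,X_h$ be sets of size at least $m_0$, and let $E\subseteq X_1\times\cdots\times X_h$ have density at least $\beta$. Then there are at least $\zeta\prod_i|X_i|^\ell$ choices of $\ell$-sets $Y_i\subseteq X_i$ with $Y_1\times\cdots\times Y_h\subseteq E$.
\end{lemma}

If every tuple in $E$ has distinct entries, then the sets $Y_i$ are necessarily disjoint.

Given $C\subseteq H$, a {\it block} is a tuple $T=(T_1,\ldots,T_k)$ of disjoint vertex sets all of whose transversals belong to $C$. It is an {\it $m$-block} if all its classes have size $m$.

\begin{lemma}\label{connect}
For all $k,r$ and $\eta>0$, there are $L$ and $m_0$ such that the following holds. Let $T,T'$ be disjoint blocks with classes of size at least $m_0$, and let $R$ be an $\eta$-rich set of size at least $m_0$ disjoint from both. Then $H[V(T)\cup V(T')\cup R]$ contains a sphere on at most $L$ vertices whose edges include a transversal of $T$ and a transversal of $T'$.
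\end{lemma}

\begin{proof}
Let $h=2k+r$. Consider the $h$-tuples $(e,f,X)$ with distinct entries such that $e$ and $f$ are transversals of $T$ and $T'$, $X\in R^r$, and $e,f$ lie in one tight component of $H[e\cup f\cup X]$. By $(R1)$, they have density at least $\eta/2$ in $\prod_iT_i\times\prod_iT_i'\times R^r$ when $m_0$ is large.

Each such tuple induces a $k$-graph on its $h$ positions, and some $k$-graph $G$ is induced by at least a $2^{-h^k}$ fraction of them. Apply Lemma~\ref{box} to these tuples. We get disjoint sets $Y_1,\ldots,Y_h$ of size $h^k$ such that, for every $g\in G$, all transversals of $(Y_i)_{i\in g}$ are edges of $H$.

In $G$, there is a sequence of distinct edges $g_0,\ldots,g_j$ from $\{1,\ldots,k\}$ to $\{k+1,\ldots,2k\}$ in which consecutive edges are adjacent. As $j<h^k$, we can choose pairwise disjoint edges $e_0,\ldots,e_j$ of $H$ such that $e_a$ is a transversal of $(Y_i)_{i\in g_a}$.

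For $1\le a\le j$, pair up the vertices of $e_{a-1}$ and $e_a$ that lie in the same $Y_i$, and pair up the two remaining vertices. Every transversal of these $k$ pairs is an edge of $H$. So they span an octahedron containing $e_{a-1}$ and $e_a$. Gluing these octahedra along $e_1,\ldots,e_{j-1}$ gives the required sphere, with $L=kh^k$.
\end{proof}

We call the sphere in Lemma~\ref{connect} a {\it connector}, and its two specified edges {\it ports}.

\section{Absorbing and covering}

A block $T$ {\it accepts} a vertex $z$ if $\{u_1,\ldots,u_{k-1},z\}\in H$ for all $u_1\in T_1,\ldots,u_{k-1}\in T_{k-1}$. Adding accepted vertices to the last class of $T$ gives a complete $k$-partite subgraph of $H$.

\begin{lemma}\label{absorb}
For all $k,m_1$ and $\eta>0$, there is $\zeta>0$ such that the following holds for all sufficiently small $\alpha>0$ and sufficiently large $n=|V(H)|$. If $V(H)$ is $\eta$-rich, then there are at most $2\alpha n$ pairwise disjoint $m_1$-blocks such that every vertex is accepted by at least $\alpha\zeta n/4$ of them.
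\end{lemma}

\begin{proof}
By $(R2)$ and Lemma~\ref{box}, every vertex is accepted by at least $\zeta n^{km_1}$ of the $m_1$-blocks. Select each $m_1$-block independently with probability $\alpha n^{1-km_1}$. By Chernoff's bound, with probability $1-o(1)$, at most $2\alpha n$ blocks are selected and every vertex is accepted by at least $\alpha\zeta n/2$ of them.

The expected number of intersecting pairs of selected blocks is at most $(km_1)^2\alpha^2n$. By Markov's inequality, with probability at least $1/2$, there are at most $2(km_1)^2\alpha^2n\le\alpha\zeta n/4$ such pairs. Take an outcome with all these properties, and delete one block from each intersecting pair.
\end{proof}

\begin{lemma}\label{cover}
Fix $k,m,m'$ and $\eta>0$. Let $R,W\subseteq V(H)$ be disjoint and sufficiently large, and suppose $R$ is $\eta$-rich. Then some $m'$-block contained in $R$ accepts at least $m^2$ vertices of $W$.
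\end{lemma}

\begin{proof}
The tuples $(u_1,\ldots,u_k,z)$ in $(R2)$ with $z\in W$ have distinct entries and density at least $\eta$ in $R^k\times W$. Apply Lemma~\ref{box} with $\ell=\max\{m',m^2\}$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $V=V(H)$, and take $r,\eta,C$ from Lemma~\ref{core}. Let $L,m_0$ be given by Lemma~\ref{connect} with $\eta/8$ in place of $\eta$. Let $M_0$ be the $k$-partite copy of $\M$ from Lemma~\ref{spheres}, put $m_1=m_0+2L+|V(M_0)|$, and take $\zeta$ from Lemma~\ref{absorb}. Choose constants, from right to left, such that
\[
1/n\ll1/m\ll\rho\ll\alpha\ll\zeta,\ \eta,\ 1/r,\ 1/m_1 .
\]

First, we build a chain of absorbers. Let $A_1,\ldots,A_a$ be the blocks given by Lemma~\ref{absorb}. For $i=1,\ldots,a-1$, use Lemma~\ref{connect} to find a connector between $A_i$ and $A_{i+1}$ that avoids all other blocks and all earlier connectors. This is possible for two reasons. Earlier connectors take at most $L$ vertices from these two blocks. Also, the blocks and connectors together have at most $2\alpha(km_1+L)n$ vertices, so the remaining vertices always form an $(\eta/2)$-rich set.

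For $i<a$, shrink $A_i$ to a block with class sizes $(2,\ldots,2,3,3,2)$ that contains its one or two ports and no other vertex of a connector. It still accepts every vertex that it accepted before. Leave $A_a$ unchanged. Let $X$ be the set of vertices in the resulting blocks and the connectors. Then $V\setminus X$ is $(\eta/2)$-rich.

Second, we set aside a reservoir. Form $R$ by taking each vertex of $V\setminus X$ independently with probability $\rho$. A single vertex changes a count in $(R1)$ by at most $rn^{r-1}$, and a count in $(R2)$ by at most $kn^{k-1}$. There are only polynomially many counts. Hence, by the bounded differences inequality, we may fix an $(\eta/4)$-rich set $R$ with $\rho n/2\le|R|\le2\rho n$.

Third, we extend the chain to cover most of $V$. Put $T^0=A_a$, and repeat the following step for $j=1,2,\ldots$, as long as at least $\rho n$ vertices of $V\setminus(X\cup R)$ are unused.
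\begin{itemize}
\item By Lemma~\ref{cover}, find a $(2m+2L)$-block $T^j$ in the unused part of $R$, and a set $W_j$ of $m^2$ unused vertices of $V\setminus(X\cup R)$ that it accepts.
\item By Lemma~\ref{connect}, find a connector between $T^{j-1}$ and $T^j$ that avoids all earlier connectors and has its other vertices in the unused part of $R$.
\end{itemize}
There are at most $n/m^2$ steps. So the number of vertices used from $R$ is at most
\[
\bigl(k(2m+2L)+L\bigr)\frac{n}{m^2}\le\frac{\eta|R|}{8r}.
\]
Thus the unused part of $R$ remains $(\eta/8)$-rich, and both lemmas apply at every step.

We now have a sequence of disjoint blocks $A_1,\ldots,A_a,T^1,T^2,\ldots$ in which consecutive blocks are joined by pairwise disjoint connectors. Each block contains one port or two disjoint ports. Inside a complete $k$-partite $k$-graph with large enough classes, any of the $k$-graphs in Lemma~\ref{spheres} can be placed so that two prescribed disjoint transversals are among its edges. In every placement below, we make the ports of the block edges, and we use no other vertex of a connector.

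Place $M_0$ in $A_a$. For each $j\ge1$, add $W_j$ to the last class of $T^j$, and place there the sphere of Lemma~\ref{spheres}$(iii)$ so that it covers all but at most two vertices of $W_j$. Let $W$ be the set of vertices lying in none of these placed subgraphs, none of the connectors, and none of $A_1,\ldots,A_{a-1}$. Then
\[
|W|\le|R|+\rho n+2n/m^2+km_1\le4\rho n<\alpha\zeta n/4-1 .
\]

Finally, we absorb $W$. Every vertex is accepted by more than $|W|$ of the blocks $A_1,\ldots,A_{a-1}$. So we can greedily assign the vertices of $W$ to distinct blocks accepting them. If $z$ is assigned to $A_i$, add $z$ to the last class of $A_i$ and cover $V(A_i)+z$ by the sphere of Lemma~\ref{spheres}$(ii)$. Cover each other $A_i$ with $i<a$ by the sphere of Lemma~\ref{spheres}$(i)$.

The placed subgraphs and the connectors now cover $V$ and form a chain. Consecutive members meet exactly in a port, which is an edge of both, and all other pairs of members are disjoint. One member is a copy of $\M$ and the rest are spheres. Starting from the copy of $\M$ and applying $(T3)$ repeatedly, we obtain a spanning copy of $\M$ in $H$.
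\end{proof}

Two questions remain open. The first is whether the term $\varepsilon n$ in Theorem~\ref{upper} can be replaced by a constant. The second concerns spanning tight components. By Theorem~\ref{comp} and Lemma~\ref{link}$(i)$, their codegree threshold lies between $c_0n/(\log k)^{24}$ and $\lceil n/3\rceil$. We have not optimized the exponent $24$, and we do not know whether the threshold divided by $n$ tends to zero as $k$ grows.

\begin{thebibliography}{99}

\bibitem{CSW} C. Chi, S. Sun, and Y. Wang, A proof of the Erd\H{o}s matching conjecture for large matchings via sharp tail probability for sums of i.i.d.\ nonnegative random variables, arXiv:2610.16203.

\bibitem{DHLNZ} F. Di Braccio, B. Hearn, J. Lada, M. Neve, and L.-M. Zhang, Spanning tight components in 4-uniform hypergraphs, arXiv:2602.23325.

\bibitem{Er} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.}, \textbf{2} (1964), 183--190.

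\bibitem{ES} P. Erd\H{o}s and M. Simonovits, Supersaturated graphs and hypergraphs, \emph{Combinatorica}, \textbf{3} (1983), 181--192.

\bibitem{GHM} A. Georgakopoulos, J. Haslegrave, and R. Montgomery, Forcing large tight components in 3-graphs, \emph{European J. Combin.}, \textbf{77} (2019), 57--67.

\bibitem{GHMN} A. Georgakopoulos, J. Haslegrave, R. Montgomery, and B. Narayanan, Spanning surfaces in 3-graphs, \emph{J. Eur. Math. Soc.}, \textbf{24} (2022), 303--339.

\bibitem{Go} W. T. Gowers, A new proof of Szemer\'edi's theorem for arithmetic progressions of length four, \emph{Geom. Funct. Anal.}, \textbf{8} (1998), 529--551.

\bibitem{Han} J. Han, Near perfect matchings in $k$-uniform hypergraphs, \emph{Combin. Probab. Comput.}, \textbf{24} (2015), 723--732.

\bibitem{HLWY} J. Han, H. Lu, B. Wang, and F. Yuan, Exact minimum $d$-degree thresholds for hypergraph perfect matchings, arXiv:2608.21347.

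\bibitem{ILMPS} F. Illingworth, R. Lang, A. M\"uyesser, O. Parczyk, and A. Sgueglia, Spanning spheres in Dirac hypergraphs, arXiv:2407.06275.

\bibitem{Kh} I. Khan, Perfect matchings in 3-uniform hypergraphs with large vertex degree, \emph{SIAM J. Discrete Math.}, \textbf{27} (2013), 1021--1039.

\bibitem{KOT} D. K\"uhn, D. Osthus, and A. Treglown, Matchings in 3-uniform hypergraphs, \emph{J. Combin. Theory Ser. B}, \textbf{103} (2013), 291--305.

\bibitem{LS} R. Lang and N. Sanhueza-Matamala, A hypergraph bandwidth theorem, arXiv:2412.14891.

\bibitem{LYY} H. Lu, X. Yu, and X. Yuan, Rainbow matchings for 3-uniform hypergraphs, \emph{J. Combin. Theory Ser. A}, \textbf{183} (2021), 105489.

\bibitem{MS} A. Milojevi\'c and B. Sudakov, Perfect matchings in hypergraphs and Feige's inequality, arXiv:2610.10380.

\bibitem{MV} M. Mirzakhani and J. Vondr\'ak, Sperner's colorings, hypergraph labeling problems and fair division, \emph{Proc. 26th ACM-SIAM Symposium on Discrete Algorithms} (2015), 873--886.

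\bibitem{Mu} J. R. Munkres, \emph{Elements of Algebraic Topology}, Addison-Wesley, 1984.

\bibitem{NSW} E. Nevo, F. Santos, and S. Wilson, Many triangulated odd-dimensional spheres, \emph{Math. Ann.}, \textbf{364} (2016), 737--762.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, \emph{J. Combin. Theory Ser. A}, \textbf{116} (2009), 613--636.

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\end{thebibliography}
\end{document}
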